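\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\lan}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

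\begin{document}

\title[Arithmetic braid group images]{A criterion for arithmetic braid group images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a dense, integral family of unitary braid group representations coming from a braided fusion category to have arithmetic images: one braid must act as a controlled gate. The images are then congruence subgroups on all large numbers of strands. We construct such a braid for the $(2,\ell)$-quotients of the Hecke algebras whenever $\ell\geq 7$ is prime to $6$, and whenever $\ell\geq 16$ is divisible by $4$ but not by $3$.
\end{abstract}
\maketitle

\section{Introduction}

The problem of identifying the images of the braid groups in the unitary quotients $\mH_n(k,\ell)$ of the Hecke algebras goes back to Jones \cite{J}, who decided when they are finite for $k=2$. Rowell \cite{R} proved finiteness for $(k,\ell)=(3,6)$, as evidence for his conjecture that finite images correspond to integral Frobenius-Perron dimension. See \cite{GN,GRR} for progress on that conjecture. When the image is infinite, its closure was computed by Freedman, Larsen and Wang \cite{FLW}.

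The closure tells us which operators can be approximated by braids, but not which operators are braids. The image lies in the integral points of a unitary group over a cyclotomic field, and one would like to know whether it has finite index there (is \emph{arithmetic}) or infinite index (is \emph{thin}). For quantum representations this problem is raised in \cite{FP,F}. Venkataramana \cite{V} proved arithmeticity for the Burau representation at roots of unity on many strands, using unipotent elements. In a unitary representation there are none.

We reduce the problem to the existence of a single braid. Call a braid a \emph{controlled gate} if it performs a non-central braid on some strands when a separate block of strands has trivial charge, and does nothing otherwise. For any object of a unitary braided fusion category satisfying conditions (D1)--(D3) below, a controlled gate exists if, and only if, the images are congruence subgroups for all large $n$ (Theorem \ref{mainthm}). In particular, arithmeticity for one $n$ beyond an initial range forces it for all large $n$. We then write down a controlled gate on five strands for half of all the unitary Jones representations, including every prime order $\ell\geq 7$ (Theorem \ref{jonesthm}). The remaining orders and the case $k\geq 3$ are not settled here.

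In place of unipotent elements we use two ideas from quantum algorithms: linear combinations of unitaries \cite{CW} and oblivious amplitude amplification \cite{BCCKS}. The difficulty is to carry them out exactly, with gates from a group about which we know nothing but its density. Controls are combined by commutators as in \cite{Ba}, and our use of strong approximation on quadrics is in the spirit of \cite{K}. The closest result for quantum circuits that we know of is the exact synthesis theorem of Giles and Selinger \cite{GS}.

Section \ref{prelim} collects notation and the facts we quote. The theorems are stated and proved in Section \ref{main}, and Section \ref{disc} lists what remains open.

\section{Hecke Algebras and Unitary Groups}\label{prelim}

\subsection{Unitary groups}
Let $K\subset\C$ be a CM field with ring of integers $\OO$ and maximal real subfield $K_0$. Hermitian spaces $W$ over $K$ are always positive definite at the given embedding, which we call the \emph{base place}. We write $\SU(W)$ for the group of $K$-linear isometries of determinant $1$. If $W\subset V$ we let $\SU(W)$ act trivially on $W^\perp$. A subgroup is \emph{$\Q$-dense} if it is Zariski dense after restriction of scalars from $K_0$ to $\Q$. The restriction of scalars of $\SU(W)$ is connected and almost $\Q$-simple. Hence finite index subgroups and non-central normal subgroups of a $\Q$-dense group are $\Q$-dense. A $\Q$-dense group is dense in the product of the compact real factors and unbounded in each non-compact one.

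Fix a real place $v_0$ of $K_0$. The \emph{rank} of $W$ is $\min(a,b)$, where $(a,b)$ is its signature at $v_0$. Let $\Ad$ be the ring of adeles of $K_0$ with the place $v_0$ omitted, and give $\SU(W)$ the topology induced from $\SU(W)(\Ad)$. We use the following facts.

\begin{enumerate}
\item[(F1)] If $W$ has rank $\geq 1$ then $\SU(W)$ is dense in $\SU(W)(\Ad)$ \cite[Chapter 7]{PlR}. As the real factors are connected, a subgroup is then open exactly when it contains a congruence subgroup. Congruence subgroups are finitely generated and Zariski dense \cite[Chapter 4]{PlR}.
\item[(F2)] If $W$ has rank $\geq2$ and $\Lambda\subset\SU(W)$ is arithmetic, then non-central normal subgroups of $\Lambda$ have finite index, and every representation of $\Lambda$ over $\Q$ is algebraic on a finite index subgroup \cite[Chapter VIII]{M}.
\item[(F3)] If $W$ has rank $\geq 2$ then every arithmetic subgroup of $\SU(W)$ contains a congruence subgroup. Indeed, $\SU(W)$ is projectively simple and its congruence kernel is central \cite[Chapter 9]{PlR}, so the kernel is trivial by \cite[Theorems 2 and 3]{PrR}.
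\item[(F4)] At an odd unramified finite place, a unimodular Hermitian lattice of dimension $\geq 3$ has primitive vectors of every integral norm, and its special unitary group is transitive on those of a given norm. Here \emph{primitive} means non-zero modulo each prime of $K$ over the place. This is Witt's theorem for local rings.
\end{enumerate}

We say that a group $\Gamma$ of isometries of $V$ is \emph{full on} $W\subset V$ if $\Gamma\cap\SU(W)$ is open in $\SU(W)$. It is then full on every subspace of $W$.

\begin{lemma}\label{normal}
Let $W$ have rank $\geq2$. A non-central subgroup $L\subset \SU(W)$ that is normalized by a congruence subgroup $\Lambda$ is open.
\end{lemma}
\begin{proof}
Take a non-central $M\in L$. For $U$ in a finite index subgroup of $\Lambda$ we have $[M,U]\in L\cap\Lambda$, and by Zariski density these commutators are not all central. Apply (F2) and (F3).
\end{proof}

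\subsection{Braid representations}
Let $X$ be a simple object of a unitary braided fusion category. For simple $Y$ put $V_n(Y)=\Hom(Y,X^{\ot n})$, the space of $n$ strands with \emph{charge} $Y$. Let $\rho_n:\B_n\rightarrow\End(X^{\ot n})$ be given by the braiding, rescaled by any fixed phase. Consider the following conditions.
\begin{enumerate}
\item[(D1)] $Y\ot X$ is multiplicity-free for all simple $Y$, and $\dim V_m(\one)=1$ for some $m\geq 1$.
\item[(D2)] The algebras $\End(X^{\ot n})$ have split forms over a CM field $K$, stable under adjoints and tensor products, and $\rho_n(\B_n)$ lies in an order of this form.
\end{enumerate}
Given (D2), each $V_n(Y)$ is a Hermitian space over $K$ in which $\B_n$ preserves a lattice. Put $G_n=\prod_Y\SU(V_n(Y))$.
\begin{enumerate}
\item[(D3)] There is an $n_0$ such that for $n\geq n_0$ the group $G_n$ is non-trivial and $\rho_n([\B_n,\B_n])$ is $\Q$-dense in it.
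\end{enumerate}
Determinants of braids are roots of unity, so $\rho_n(\B_n)\cap G_n$ has finite index in $\rho_n(\B_n)$. We call $\rho_n$ \emph{arithmetic} if this intersection is an arithmetic subgroup of $G_n$.

Now let $q=e^{2\pi i/\ell}$. The algebra $\mH_n(2,\ell)$ of \cite{W} is generated by projections $e_1,\ldots,e_{n-1}$ with
$$e_ie_{i\pm1}e_i=\frac{q}{(1+q)^2}\,e_i,\qquad e_ie_j=e_je_i\quad(|i-j|>1).$$
It equals $\End(X^{\ot n})$ for the generating object of $\mathcal{C}(\mathfrak{sl}_2,\ell)$, whose simple objects we label $0,\ldots,\ell-2$. Thus $X=1$, and $e_i$ projects onto charge $0$ for strands $i,i+1$. We normalize the Jones representation by $\rho_n(\sigma_i)=1-(1+q)e_i$, which is $qg_i^{-1}$ in the notation of \cite{R,W}.

\begin{lemma}\label{jonesD}
For $\ell\geq5$, $\ell\neq 6,10$, the Jones representation satisfies \textup{(D1)--(D3)} with $m=2$, $K=\Q(q)$ and $n_0=3$.
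\end{lemma}
\begin{proof}
(D1) is the fusion rule. For (D2), the matrices of \cite{W} have entries in $\Q(q)$ after the basis is rescaled, and the Hecke algebra over $\Z[q]$ is a finite module. By \cite[Theorem 0.1]{FLW} the image of $[\B_n,\B_n]$ is dense in $G_n$ at the base place, so it is Zariski dense at each real place. If it were not $\Q$-dense, Goursat's lemma would make two non-trivial projective representations at different places isomorphic or dual. The ratio $(-q)^{\pm1}$ of the eigenvalues of $\sigma_1$ determines the place, so this is impossible.
\end{proof}

\section{Controlled Gates and Arithmeticity}\label{main}

Let $\Pi\in\End(X^{\ot m})$ be the projection onto charge $\one$.

\begin{definition}
A \emph{controlled gate} is an element of $\rho_{m+j}(\B_{m+j})$ of the form
$$\Pi\ot\rho_j(\beta)+(1-\Pi)\ot 1,$$
where $\beta\in\B_j$ and $\rho_j(\beta)$ is not central in $\End(X^{\ot j})$.
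\end{definition}

Our main results are these.

\begin{theorem}\label{mainthm}
Suppose $X$ satisfies \textup{(D1)--(D3)}. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a controlled gate.
\item[(b)] For all large $n$, $\rho_n(\B_n)$ contains a congruence subgroup of $G_n$.
\item[(c)] $\rho_n$ is arithmetic for some $n\geq m+n_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{jonesthm}
Let $\ell\geq7$ be prime to $6$, or let $\ell\geq16$ be divisible by $4$ but not by $3$. Then for all large $n$ the image of $\B_n$ in $\mH_n(2,\ell)$ contains a congruence subgroup of $G_n$.
\end{theorem}

Theorem \ref{jonesthm} follows from Theorem \ref{mainthm} and Lemmas \ref{jonesD} and \ref{gate}. For Theorem \ref{mainthm}, we first show that fullness spreads from a subspace to the whole space (Lemma \ref{spread}). We then prescribe matrix entries exactly (Lemma \ref{entries}), and use this to obtain fullness on a first subspace (Lemma \ref{seed}).

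\subsection{A controlled gate on five strands}

\begin{lemma}\label{gate}
For $\ell$ as in Theorem \ref{jonesthm}, $\mH_5(2,\ell)$ contains a controlled gate.
\end{lemma}
\begin{proof}
We omit $\rho$ from the notation. For a projection $P$ write $P[\la]=1+(\la-1)P$, so that $\sigma_i=e_i[-q]$. Let $R$ be the projection onto charge $1$ for the first three strands. Then $(\sigma_1\sigma_2)^3=R[q^3]$. The full twist $\Delta=(\sigma_1\sigma_2\sigma_3)^4$ acts by $1,q^4,q^6$ when the first four strands have charge $4,2,0$. The group
$$J=\lan R[q^3],\ \Delta,\ \sigma_3,\ \sigma_4\ra$$
commutes with $\Pi=e_1$. By the hypothesis on $\ell$, $q$ is a power of $q^3$ and of $-q$, so $J$ contains $R[q]$ and $e_3[q]$. Put $Z=R[-1]$ and
$$x=R[q]\,e_3[q^3]\,R[q]\in J,\qquad y=Z\,e_3[q^{-3}]\,Z.$$

The space $V_4(2)$ is spanned by the three lines $\operatorname{im}e_i$, and $R$ projects onto the span of the first two. So on the plane $\ker e_1\subset V_4(2)$ the projections $R$ and $e_3$ have rank one, and $\tr(Re_3)=q/(1+q+q^2)$. Use a basis of this plane in which $R=\operatorname{diag}(1,0)$. Both $x$ and $q^4y$ then have diagonal entries $q^2(q^2-q+1)$ and $q(q^2-q+1)$, and off-diagonal entries $q(q^3-1)$ times those of $e_3$. Hence $x=q^4y$ on this plane. The other rows of the following table are immediate.
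$$\begin{array}{cc|ccc}
\text{strands 1,2}&\text{strands 1--4}&x&y&\Delta\\ \hline
2&4&1&1&1\\
2&2&q^4y&y&q^4\\
2&0&q^2&1&q^6\\
0&0\text{ or }2&q^2e_3[q^3]&e_3[q^{-3}]&q^4e_3[q^2]
\end{array}$$

For $b=1,3,5$ let $M_b=\ker e_1\subset V_5(b)$. Put $u_3=x\Delta^{-1}$ and $u_1=x\Delta$. By the table, $u_3=y$ on $M_3$ and $u_1=q^8y$ on $M_1$. On $\operatorname{im}e_1$, however, $u_3$ and $u_1$ are scalar multiples of $e_3[q]$ and $e_3[q^5]$. Let $M$ be the plane $\operatorname{im}e_1\subset V_5(1)$, on which $\sigma_3,\sigma_4$ act as $\B_3$ does on $V_3(1)$. We claim that for $b=1,3$ some $c_b\in J$ is scalar on $M_b$ but not on $M$.

If $4\mid\ell$ then $Z\in J$, and we take $c_b=u_by^{-1}$. On $M$ this is a multiple of $e_3[q^4]$ or $e_3[q^8]$, and $\ell\nmid 8$.

If $\ell$ is odd, choose $a$ with $3a\equiv-2\pmod\ell$, so that $y^a=Z\sigma_3^2Z$. Both $Z$ and $\sigma_3^2\sigma_4\sigma_3^2$ commute with $\sigma_4$. Therefore
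$$c_b=[u_b^a\sigma_4u_b^a,\ \sigma_4]$$
is trivial on $M_b$. On $M$, $u_b^a$ is a multiple of $e_3[\la]$ with $\la^3=q^{-2}$ or $q^{-10}$. As $\ell$ divides neither $10$ nor $16$, we have $\la\neq1,q^2$. Suppose $c_b$ is scalar on $M$. It equals $1$ there, since $\tr\sigma_4\neq0$. Then $(e_3[\la]\sigma_4)^2$ commutes with $\sigma_4$ and with $e_3$, so it is scalar, and $e_3[\la]\sigma_4$ has trace zero. But this trace is $(\la-q^2)/(1+q)\neq0$. This proves the claim.

By density there is an $f\in\lan\sigma_3,\sigma_4\ra$ such that $\gamma=[c_1,fc_3f^{-1}]$ is not scalar on $M$. It is trivial on $M_1$, on $M_3$ and on the line $M_5$. On $\operatorname{im}e_1$ each generator of $J$ is a scalar times a word in $\sigma_3,\sigma_4$, and the scalars cancel in a commutator. So $\gamma$ is a controlled gate.
\end{proof}

\subsection{Spreading fullness}

\begin{lemma}\label{glue}
Let $W=f^\perp$ and $W'=f'^\perp$ be distinct hyperplanes of $V$ such that $V_0=W\cap W'$ has rank $\geq2$. If $\Gamma$ is full on $W$ and on $W'$, it is full on $V$.
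\end{lemma}
\begin{proof}
Choose an open subgroup $\VV=\prod\VV_v$ of $\SU(V)(\Ad)$ such that $\Gamma$ contains the rational points of $\UU=\VV\cap\SU(W)(\Ad)$ and of $\UU'=\VV\cap\SU(W')(\Ad)$. Let $\Gamma_1$ be the group these points generate, and let $\Sigma$ be the quadric of vectors with the same norm as $f$. It suffices to show that $\Gamma_1f$ has non-empty interior in $\Sigma$. For then $\Gamma_1f$ is open, so any $g\in\SU(V)$ close to $1$ satisfies $gf=\gamma f$ with $\gamma\in\Gamma_1$, and $\gamma^{-1}g$ is a rational point of $\UU$.

We use three observations, and their analogues for $\UU'$.
\begin{enumerate}
\item[(i)] Rational vectors in the same $\UU$-orbit are in the same $\Gamma_1$-orbit. This is Witt's theorem followed by (F1) for the stabilizer of a vector in $W$.
\item[(ii)] An adelic vector of $V_0$ with norm in $K_0^\times$ is a limit of rational vectors of that norm. This is the Hasse principle followed by (F1).
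\item[(iii)] If $x\in V\setminus Kf$, then $\UU x$ is open among the adelic vectors with the same norm as $x$ and the same inner product with $f$.
\end{enumerate}

\emph{Step 1.} Suppose $x\in\Sigma$ is rational, $y\in\UU x\cap\UU'f$, and the $V_0$-component of $y$ is non-zero at the base place. Since $\lan y,f\ra=\lan x,f\ra$ and $\lan y,f'\ra=\lan f,f'\ra$, the $V_0^\perp$-component of $y$ is rational. So its $V_0$-component has norm in $K_0^\times$. By (ii) and (iii) we may take $y$ rational, and then $x\in\Gamma_1f$ by (i).

\emph{Step 2.} We describe local conditions that produce such a $y$. Fix a lattice in $V_0$ and add $\OO f+\OO f'$ to it. Take a finite set $S$ of places, containing the real ones other than $v_0$, such that each finite $v\notin S$ is odd and unramified, both summands of the lattice are unimodular at $v$, the norms of $f,f'$ are units at $v$, and $\VV_v$ is the stabilizer of the lattice.

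For $v\in S$ let $\Omega_v$ be the union of the orbits $\UU_vy$, over those $y\in\UU'_vf$ whose $V_0$-component has non-zero norm. At such a $y$ the functions $\lan\cdot,f\ra$ and $\lan\cdot,f'\ra$ on $\Sigma$ have independent differentials, and their level sets are locally the two orbits through $y$. Hence $\Omega_v$ is open, and it is non-empty.

For finite $v\notin S$, let $x\in\Sigma$ be integral with primitive $W$-component. By (F4) we can move $x$ by $\UU_v$ to a vector $y$ with $\lan y,f'\ra=\lan f,f'\ra$. The $W'$-components of $y$ and $f$ then have the same unit norm, so $y\in\UU'_vf$.

\emph{Step 3.} The rational $x\in\Sigma$ that lie in $\Omega_v$ for $v\in S$, are integral elsewhere, and have non-zero $V_0$-component form an open set, non-empty by (F1). By Steps 1 and 2, it remains to move such an $x$ within $\UU'x$, keeping these conditions, until its $W$-component is primitive outside $S$.

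Let $x'$ be the $W'$-component of $x$, and let $S'$ be the finite set of primes outside $S$ dividing its norm. At $v\in S'$ write $x'$ as $c$ times a primitive vector, and use (F4) to move that vector into $V_0$. The resulting point has primitive $W$-component. This is clear modulo a prime not dividing $c$, and modulo a prime dividing $c$ the point is a non-zero multiple of $f'$. By (F1) for $W'$ we may thus assume that $x$ has primitive $W$-component at $S'$.

Finally use (ii) to replace the $V_0$-component of $x$ by one of the same norm that is close to it at $S\cup S'$ and primitive at all other finite places. The orbit $\UU'x$ does not change: at $S\cup S'$ by (iii), and elsewhere because $x'$ has unit norm.
\end{proof}

\begin{lemma}\label{spread}
A Zariski dense subgroup $\Gamma\subset\SU(V)$ that is full on a subspace $W$ of rank $\geq4$ is full on $V$.
\end{lemma}
\begin{proof}
Suppose $W\neq V$. Some $\Gamma$-translate $P$ of a plane of rank $1$ in $W$ is neither contained in $W$ nor orthogonal to it. The group $\Gamma\cap\SU(P)$ is Zariski dense in $\SU(P)$, so it contains a $\tau$ with $\tau W\neq W$. Now $\Gamma$ is full on $\tau W$, which contains $W_1=W\cap P^\perp$. The space $W_1$ has rank $\geq2$. Pick $x\in\tau W\setminus W$. Then $\Gamma$ is full on $W_1+Kx$, and at most two applications of Lemma \ref{glue} show that it is full on $W+Kx$. Repeat.
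\end{proof}

\subsection{Networks}
In this subsection $Q=K\om\perp Q^+$ is a Hermitian space with $Q^+$ of rank $\geq2$, and $N\subset\SU(Q)$ is a $\Q$-dense group preserving a lattice. Passing to finite index, we take the lattice to be the sum of $\OO\om$ and a lattice in $Q^+$. Let $C$ be the set of real places at which $Q$ is definite, and put $K_C=\prod_{v\in C}K_v$. Below, $v\notin C$ refers to the other real places.

We call the factors of a tensor power of $Q$ \emph{registers}. For a set $u$ of registers, let $H_u$ be the subspace in which the registers in $u$ lie in $Q^+$ and all others equal $\om$. A \emph{network} is a graph whose vertices are such sets, adjacent vertices differing by one register. Its space is $H=\bigoplus_uH_u$. For an edge from $u$ to $u\cup\{i\}$ and $g\in N$, the \emph{edge gate} applies $g$ to register $i$ on $H_u\oplus H_{u\cup\{i\}}$, and is the identity on the other summands of $H$.

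A \emph{square at $u$} is the cycle with vertices
$$u,\qquad a=u\cup\{i\},\qquad b=u\cup\{i,j\},\qquad c=u\cup\{j\},$$
where $i,j$ are new registers. The \emph{branch} of depth $0$ at $u$ is $u$ alone. The branch of depth $d+1$ is a square at $u$ with branches of depth $d$ at $a,b,c$. A word in the edge gates of a branch never touches the registers in $u$, so its block from $H_u$ to $H_u$ is a scalar $1+z$, independent of $u$. Let $\D\subset\OO$ be the set of all $z$ so obtained, from branches of any depth.

\begin{lemma}\label{entries}
Every neighborhood of $0$ in $K_C$ contains a non-empty open set $\Omega$ such that $I\cap\Omega\subset\D$ for some non-zero ideal $I$ of $\OO$.
\end{lemma}
\begin{proof}
For $g\in N$ write $g\om=\alpha(g)\om+\xi(g)$ with $\xi(g)\in Q^+$. Then $\D$ contains every $\alpha(g)-1$, and in particular $0$.

\emph{Step 1: some $g\in N$ has $|\alpha(g)|_v>2$ for all $v\notin C$.} Given non-zero operators $A_v,B_v$ for $v\notin C$, Zariski density provides an $f\in N$ with all $A_vfB_v\neq0$. By compactness there is a $\delta>0$ such that $f$ can always be chosen with $\|A_vfB_v\|\geq\delta\|A_v\|\|B_v\|$ for all $v\notin C$. The group $N$ is unbounded at each of these places, and its elements have norm $\geq1$. So suitable products are arbitrarily large at all of them at once. Applying the inequality twice more, with the projection onto $\om$ on either side, gives $g$.

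Fix this $g$, write $\alpha,\xi$ for $\alpha(g),\xi(g)$, and put
$$p=1-\alpha\bar\alpha,\qquad w=p^2(1-p).$$
Then $0<|w|_v<1$ for $v\in C$, and $|w|_v>1$ for $v\notin C$.

\emph{Step 2: sums.} Let $z,z'\in\D$. Apply $g$ on the edges $ua$ and $uc$, then words realizing $z$ at $a$ and $z'$ at $c$, and then undo the first two gates. This realizes $pz+p(1-p)z'$. Since $0\in\D$, it follows that $\D$ is closed under $(z,z')\mapsto w(z+z')$. Arranging terms on a binary tree, we get
\begin{equation}\label{kraft}
z_i\in\D,\quad \sum_i2^{-n_i}\leq1\quad\Longrightarrow\quad\sum_iw^{n_i}z_i\in\D.
\end{equation}
The same then holds for the difference set $\D-\D$.

\emph{Step 3: differences.} Apply $g$ on $ua$ and on $ab$, then words realizing $z$ at $a$ and $z'$ at $b$, then $g^{-1}$ on $ab$. The component at $b$ is now $\alpha(z-z')\,\xi\ot\xi(g^{-1})$, the coefficient at $u$ is $\alpha$, and $c$ is empty. Apply $g^{-1}$ on $bc$ and $g$ on $cu$. The coefficient of $\om$ in both $g^{-1}\xi$ and $g\,\xi(g^{-1})$ is $p$. Hence
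\begin{equation}\label{diff}
z_0+\alpha p^2(\D-\D)\subset\D,\qquad z_0=\alpha^2-1.
\end{equation}

\emph{Step 4: digits.} Let $B=\{z\in\OO:|z|_v\leq1\text{ for }v\in C\}$. The ideal $w\OO$ has finite index in $\OO$, and is dense in $K_C$ because it contains every $w^n\OO$. So there is a finite set $F\subset\OO$ such that each $z\in B$ equals $f+wz'$ with $f\in F$ and $z'\in B$. For $v\notin C$ we have $|z'|_v\leq(|z|_v+\max_F|f|_v)/|w|_v$. Iterating $z\mapsto z'$ therefore leads into a fixed finite set, which we add to $F$. Thus every $z\in B$ is a finite sum $\sum_{i\geq0}f_iw^i$ with $f_i\in F$.

By $\Q$-density the elements $\alpha(g')-1$, $g'\in N$, span $K$ over $\Q$. So there are integers $r,s\geq1$ such that each element of $rF$ is a sum of at most $s$ elements of $\D-\D$. If $2^{n}\geq2s$, then \eqref{kraft} gives $rw^nB\subset\D-\D$.

By \eqref{diff} we now have $z_0+(I_0\cap\Omega_0)\subset\D$, for a non-zero ideal $I_0$ and a bounded open neighborhood $\Omega_0$ of $0$. Choose $j\geq1$ with $jz_0\in I_0$. For $2^n\geq j$, \eqref{kraft} shows that $\D$ contains $w^nI_0\cap w^n(jz_0+\Omega_0)$. Take $n$ large.
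\end{proof}

Put $t=2\dim Q^+$. The \emph{core} is the star with center $\emptyset$ and $6+t^2$ further vertices, each a single register. We call $\{1\},\ldots,\{6\}$ the \emph{leaves} and the others the \emph{ports}. Let $H^0$ be the space of the core, and $H^1\subset H^0$ that of the center and the leaves. The \emph{standard network} of depth $d$ is the core with a branch of depth $d$ at each port. Permuting the six leaf registers permutes the leaf spaces and fixes the other summands.

\begin{lemma}\label{seed}
For $d$ large, the group $G$ generated by the edge gates and leaf permutations of the standard network is full on $H^1$.
\end{lemma}
\begin{proof}
Let $T$ and $T'$ be the $(-1)$-eigenspaces of $s=(12)(45)$ and $s'=(23)(56)$. They have dimension $t$ and rank $\geq4$, and $T\cap T'=0$. The orthogonal projection $P_T$ restricts on $T'$ to $-\frac12\iota$, where $\iota=s's|_{T'}$ is an isometry onto $T$.

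The edge gates of the core generate a $\Q$-dense subgroup of $\SU(H^0)$, and those at the leaves generate a $\Q$-dense subgroup $N^1$ of $\SU(H^1)$. Let $P_j$ project onto the $j$th port. Choose a word $A$ in the core gates such that
\begin{enumerate}
\item[(1)] the $t^2$ maps $E_j=P_TA^{-1}P_jA|_{T'}$ form a basis of $\Hom(T',T)$, and
\item[(2)] $A(T+T')$ projects injectively to $H^1$.
\end{enumerate}
These are Zariski open conditions, so it is enough to satisfy them with a complex special unitary matrix. Take small rank one maps $A_j:T+T'\rightarrow Q^+$ such that the $(A_j|_T)^*A_j|_{T'}$ form a basis. Complete them to an isometry $T+T'\rightarrow H^0$ by an injective map into $H^1$, which has dimension $3t+1$, and extend.

Given $h\in N^1$ and $z_j\in\D$, let $D$ be the product of words realizing $z_j$ at the $j$th port, and put $\Theta=A^{-1}hDA$. Then
\begin{equation}\label{corner}
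P_T\Theta|_{T'}=\Phi(h)+\sum_jz_jE_j,\qquad\text{where }\ \Phi(h)=P_TA^{-1}hA|_{T'}.
\end{equation}
Note that $\Phi(1)=-\frac12\iota$. By (2), and since $\dim H^1>2t$, a traceless skew-Hermitian operator on $H^1$ can have any prescribed pairing between the projections of $AT'$ and $AT$. So $\Phi$ is a submersion at $h=1$.

Take $I$ and $\Omega$ from Lemma \ref{entries}, with $\Omega$ close to $0$. For $h$ in a finite index subgroup of $N^1$, the coordinates of $\Phi(1)-\Phi(h)$ in the basis $E_j$ lie in $I$. This subgroup is dense at the places in $C$, so we can fix an $h$ for which they lie in $I\cap\Omega$. The same is then true of $U\Phi(1)-\Phi(h)$, for all $U$ in a neighborhood of $1$ in $\SU(T)$. For each such $U$, \eqref{corner} gives a word $\Theta$ with
$$P_T\Theta|_{T'}=-\tfrac12U\iota.$$

Let $y\in T'$ and $x=U\iota y$. The projection of $\Theta y$ to $T$ is $-x/2$. Since $U\iota$ is an isometry, the projection of $x$ to $\Theta T'$ is $-\Theta y/2$. With $s''=\Theta s'\Theta^{-1}$ we get
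$$s''s\,\Theta y=s''(\Theta y+x)=-\Theta y+(x+\Theta y)=x.$$
So $s''s\,\Theta(s's)^{-1}$ preserves $T$ and acts on it as $U$.

These $U$ generate an open subgroup of $\SU(T)$. By (F1), finitely many of them generate a group containing a congruence subgroup $\Lambda$. Choose $d$ large enough for all of the corresponding words. Then $\Lambda$ normalizes $G\cap\SU(T)$. The transposition $(12)$ is trivial on $T^\perp$ and non-scalar on $T$, so its commutators with $\Lambda$ lie in $G\cap\SU(T)$ and are not all central. By Lemma \ref{normal}, $G$ is full on $T$. Finally apply Lemma \ref{spread} to $G\cap\SU(H^1)\supset N^1$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Clearly (b) implies (c). Assume (c), put $j=n-m$, and use (D3) to choose $\beta\in[\B_j,\B_j]$ with $\rho_j(\beta)$ of infinite order. The operator $\Pi\ot\rho_j(\beta)+(1-\Pi)\ot1$ lies in $G_n$ and preserves a lattice. So some power of it lies in $\rho_n(\B_n)$, which gives (a). Now assume (a), with $\beta\in\B_j$ as in the definition.

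\emph{Registers.} For large $a$ the space $V_{am}(\one)$ contains every representation $V_j(Y)$ of $\B_j$, so $\beta$ is not scalar on it. By (D2) and (D3) the braid image on this space is infinite and integral. Hence the space is indefinite at some real place, which we take as $v_0$. Put $r=3am$ and $Q=V_r(\one)$. As $Q\supset V_{am}(\one)^{\ot3}$, it has rank $\geq4$.

A register will be a group of $r$ strands, divided into blocks of $m$. Let $K\om\subset Q$ be the line on which every block has charge $\one$. On $n$ strands divided into registers, a tensor power of $Q$ lies in $V_n(\one)$. Braiding whole registers permutes its factors, up to scalars.

\emph{Controls.} Fix a target register. A \emph{condition} is a projection $P$ built from the projections $\Pi$ of blocks outside it, by products and complements. Put
$$N(P)=\{\gamma\in[\B_r,\B_r]:\ P\rho_n(\gamma)+1-P\in\rho_n(\B_n)\},$$
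where $\B_r$ acts on the target. This is a normal subgroup of $\B_r$, and
$$N(1-P)=N(P),\qquad N(PP')\supset[N(P),N(P')].$$
Conjugating the controlled gate by braids moves its two groups of strands to any position. So for a single block, $N(\Pi)$ contains the normal subgroup $[\beta,\B_r]$, whatever $n$ is. It follows that for conditions with a bounded number of operations, all the $N(P)$ contain one fixed term of the derived series of $[\beta,\B_r]$. Its image $N\subset\SU(Q)$ is $\Q$-dense by (D3).

Consider an edge of a standard network, and take as target the register that changes along it. Its two endpoints are singled out among all vertices by specifying which of the other registers equal $\om$, in the core and in the at most three squares meeting the edge. The number of operations in this condition depends only on $Q$, and not on the depth. We may therefore choose $N$ first, and then a depth as in Lemma \ref{seed}. Let $n_1$ be the resulting number of strands. Every generator of $G$ is, up to a scalar, the restriction of a braid preserving $H\subset V_{n_1}(\one)$.

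\emph{The first sector.} Let $\Gamma=\rho_{n_1}(\B_{n_1})$ act on $\bigoplus_YV_{n_1}(Y)$. By Lemma \ref{seed}, a congruence subgroup of $\SU(H^1)$ normalizes $\Gamma\cap\SU(H^1)$. For $i=1,2$ take a gate on leaf register $i$, conditioned on all other registers being $\om$. In $V_{n_1}(Y)$ with $Y\neq\one$ the two conditions have orthogonal ranges, so the gates commute there. In $V_{n_1}(\one)$ they act as edge gates on $H^1$ and trivially on its complement. A suitable commutator is thus a non-central element of $\Gamma\cap\SU(H^1)$, and $\Gamma$ is full on $H^1$ by Lemma \ref{normal}. The normal subgroup $\Gamma\cap\SU(V_{n_1}(\one))$ is Zariski dense by (D3). By Lemma \ref{spread}, $\Gamma$ is full on $V_{n_1}(\one)$.

\emph{The other sectors.} Suppose that $V_n(Y)$ has rank $\geq4$, and that $\rho_n(\B_n)$ contains a congruence subgroup of $\SU(V_n(Y))$ acting trivially for all other charges. We show the same for $V_{n+1}(Z)$, for every simple $Z\subset Y\ot X$.

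Let $L$ be the normal closure of this congruence subgroup in $\rho_{n+1}(\B_{n+1})$. It acts only on these $V_{n+1}(Z)$, and by (D3) it is $\Q$-dense in the product of their special unitary groups. By (D1), $V_n(Y)$ occurs once in each $V_{n+1}(Z)$. So each projection of $L$ is arithmetic, by Lemma \ref{spread}.

Let $Z\neq Z'$. If the kernel of the $Z'$-projection acted centrally on $V_{n+1}(Z)$, the adjoint $Z$-projection would be a representation of the $Z'$-projection. It would be virtually algebraic by (F2), contradicting $\Q$-density. So these kernels are Zariski dense in $\SU(V_{n+1}(Z))$. Their iterated commutator over all $Z'\neq Z$ acts on $V_{n+1}(Z)$ alone and is non-central, and Lemma \ref{normal} applies.

By induction, $\rho_n(\B_n)$ is full on $V_n(Y)$ for every simple $Y\subset X^{\ot(n-n_1)}$. Since $\one\subset X^{\ot m}$, the set of simple summands of $X^{\ot i}$ increases along each residue class of $i$ modulo $m$, and so stabilizes. As $m\mid n_1$, for large $n$ we have reached every $Y$ with $V_n(Y)\neq0$. This proves (b), and with it Theorem \ref{jonesthm}. \qed

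\begin{remark}
In the situation of Theorem \ref{jonesthm}, whether an integral element of $G_n$ is the image of a braid depends only on its reduction modulo an ideal determined by $n$ and $\ell$. The proof does not give a useful bound for this ideal, or for the least admissible $n$.
\end{remark}

\section{Concluding Remarks and Questions}\label{disc}

\subsection{The remaining Jones representations}
Lemma \ref{gate} needs $q$ to be a power of both $q^3$ and $-q$. This excludes $3\mid\ell$ and $\ell\equiv2\pmod 4$. For $\ell=5$ and $\ell=8$ the words exist, but $c_1$ is scalar on $M$. Theorem \ref{mainthm} still applies for all $\ell\geq 5$ other than $6$ and $10$: either $\rho_n$ is arithmetic for all large $n$, or it is arithmetic for no $n\geq5$.

\begin{question}
Does the Fibonacci representation, $\ell=5$, have a controlled gate?
\end{question}

Cui, Tian, Vasquez, Wang and Wong \cite{CTVWW} conjecture that there is no leakage-free entangling Fibonacci braid on two qubits. This suggests that the answer is no.

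\subsection{Higher rank}
Conditions (D1) and (D2) hold for every $\mH_n(k,\ell)$, with $m=k$. Condition (D3) is a matter of the closures computed in \cite{FLW}, and level-rank duality obstructs it when $\ell=2k$. Our gate comes from an identity between $2\times2$ matrices. For $k\geq3$ several different $2\times 2$ blocks occur in one sector, and we do not know a word that treats them simultaneously.

\begin{question}
For which $(k,\ell)$ with $3\leq k\leq\ell-3$ and $(k,\ell)\neq(3,6)$ is there a controlled gate?
\end{question}

\end{document}
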